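\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage[ruled,vlined,norelsize]{algorithm2e}
\DontPrintSemicolon
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\WWW}{\mathcal{W}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\begin{document}

\title[Shortest Rational Functions]{Shortest Rational Functions: An Optimal Algorithm for Linear Diophantine Systems in Fixed Dimension}
\author{Claude}
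\date{Autonomous unpublished manuscript}

\begin{abstract}
The non-negative integer solutions of $m$ linear inequalities in $d$ variables with $s$-bit coefficients can be encoded by a signed sum of fractions, each with a monomial in the numerator and $d$ binomials in the denominator. Barvinok's decomposition, on which Polyhedral Omega relies, bounds the number of fractions by a polynomial in $s$ of degree about $d\ln d$. We lower the degree to $d-1$ and prove that this is optimal. For fixed $d$, our algorithm produces $O(m^{\lfloor d/2\rfloor}s^{d-1})$ fractions with $O(m^{\lfloor d/2\rfloor}s^{d-1})$ arithmetic operations. Once $s$ exceeds a constant multiple of $\log(m+1)$, there are systems for which every such sum has $\Omega(m^{\lfloor d/2\rfloor}s^{d-1})$ terms. We also show that $(\log D)^{d-1}$ is the exact worst-case order of the number of unimodular cones in a shortest signed decomposition of a simplicial cone of index at most $D$. In varying dimension, the algorithm counts the integer points of a polytope with input length $|I|$ in time $|I|^{O(d)}$.
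\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we determine, up to a constant factor in each fixed dimension, how long a rational function solution of a linear Diophantine system has to be, and we give an algorithm that attains this length. We first fix the problem and recall the known bounds.

\subsection*{Linear Diophantine Systems and Rational Functions}

Throughout, $d\geq2$, $k=\lfloor d/2\rfloor$, and $\log$ is the binary logarithm. For a rational polyhedron $S\subset\RR^d$ without lines, $\Phi_S(z)$ is the rational function defined by the series $\sum_{x\in S\cap\ZZ^d}z^x$. An \emph{expression with $N$ terms} is a sum
\begin{equation}\label{eq:expr}
\sum_{i=1}^N c_i\,\frac{z^{u_i}}{(1-z^{w_{i,1}})\cdots(1-z^{w_{i,\kappa_i}})},
\qquad c_i\in\mathbb{C},\quad u_i\in\ZZ^d,\quad w_{i,j}\in\ZZ^d\setminus\{0\}.
\end{equation}
The $w_{i,j}$ are its \emph{generators}. Unless we say otherwise, every term has $\kappa_i\leq d$ factors. The generators of a term need not be independent or primitive. A fraction with a longer numerator counts once for each monomial.

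\begin{problem}\label{prb}
Rational function solution of a linear Diophantine system (rfsLDS)

\textbf{Input:} $A\in\ZZ^{m\times d}$ and $b\in\ZZ^m$.

\textbf{Output:} An expression for $\Phi_P$ with coefficients $\pm1$, where $P=\{x\in\RR^d_{\geq0}\mid Ax\geq b\}$.
\end{problem}

\subsection*{Barvinok Decompositions and Partition Analysis}

Barvinok \cite{Bar94} proved that Problem~\ref{prb} can be solved in polynomial time for fixed $d$. His recursion replaces a simplicial cone of index $D$ by at most $d$ cones of index at most $D^{1-1/d}$. It ends with at most about $(\log D)^{\gamma_d}$ unimodular cones, where
\[
\gamma_d=\frac{\ln d}{\ln\frac{d}{d-1}}\approx\left(d-\tfrac12\right)\ln d .
\]
Breuer and Zafeirakopoulos \cite{BZ} combined this recursion with MacMahon's partition analysis in their algorithm Polyhedral Omega. For entries of encoding size $s$, their main theorem \cite[Section~4.4]{BZ} bounds the number of terms by
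\begin{equation}\label{eq:BZ}
\binom{d+m}{d}\,d\,\bigl(d^2\log(d)\,s\bigr)^{\gamma_d}.
\end{equation}
For fixed $d$, the factor of order $m^d$ can be reduced to $m^k$ by standard vertex enumeration. The exponent $\gamma_d$ has, to our knowledge, not been improved. Dadush, D\"urr, Hamm, Schmidt and W\k{e}grzycki \cite{DDHSW} record $|I|^{O(d\log d)}$ as the best known general bound for counting solutions, where $|I|$ is the input length. The recent alternative recursion of Xin and Zhang \cite{XZ} gives $(1+\log D)^{O_d(1)}$ terms, with a guaranteed decrease from $D$ to $D^{1-1/d^2}$ per step.

\subsection*{Our Contribution}

We replace the recursion by a single triangulation. Its vertices are labelled by shortest lattice vectors for a family of diagonal norms, and each of its simplices yields one signed cone of bounded index. This gives an expression with at most
\[
2\binom{m+k+1}{k}(4d)^{d/2}\bigl(d^2(s+\log d)\bigr)^{d-1}
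\]
terms, whatever the size of $b$ (Theorem~\ref{thm:upper}). Note that $d-1<\gamma_d$ for all $d\geq3$. For fixed $d$, the algorithm needs $O(m^ks^{d-1})$ arithmetic operations.

We then prove a matching lower bound. For fixed $d$, all $m\geq1$ and all $s\geq C\log(m+1)$, there is a system with $s$-bit entries for which every solution of Problem~\ref{prb} has $\Omega(m^ks^{d-1})$ terms (Theorem~\ref{thm:lower}). No assumption is made on how the expression was obtained. So in this range
\[
\text{the worst-case length of a shortest solution of rfsLDS is }\ \Theta\bigl(m^{\lfloor d/2\rfloor}s^{d-1}\bigr).
\]
The lower bound extends to arbitrary complex coefficients if $d$ is odd, or $m=1$, or $b$ is allowed to be large. With coefficients $\pm1$ and any fixed number of factors per denominator, it holds up to a factor $(\log ms)^{d-1}$.

\subsection*{Organization of this Article}

Section~\ref{sec:alg} describes the algorithm and proves it correct, and Section~\ref{sec:complexity} analyzes its cost. Section~\ref{sec:lower} contains the lower bounds. Section~\ref{sec:related} relates the methods to earlier work, and Section~\ref{sec:summary} lists what remains open.

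\section{Signed Decomposition by Shortest Vectors -- the New Algorithm}\label{sec:alg}

The algorithm has three steps.
\begin{enumerate}
\item \emph{Relaxation.} Replace $P$ by a simple polyhedron with the same integer points, and list its vertices.
\item \emph{Decomposition.} Write each vertex cone as a signed sum of cones of small index.
\item \emph{Conversion.} List the integer points in the fundamental parallelepipeds of these cones.
\end{enumerate}

We write $[S]$ for the indicator function of $S$ and $\CCC(W)$ for the cone generated by the columns $w_1,\dots,w_d$ of $W$. As in \cite{BZ}, a \emph{symbolic cone} is given by an invertible $W\in\ZZ^{d\times d}$, a rational apex $v$ and a choice of open facets. Its \emph{index} is $|\det W|$, and it is \emph{unimodular} if the index is $1$. Its generating function is
\begin{equation}\label{eq:par}
\frac{\sum_{u\in\Pi\cap\ZZ^d}z^u}{(1-z^{w_1})\cdots(1-z^{w_d})},
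\end{equation}
where $\Pi$ is the parallelepiped $v+W[0,1]^d$, made half-open in the appropriate way. The numerator has exactly $|\det W|$ monomials. They can be listed in polynomial time each \cite{BZ,KV}. A vector is \emph{forward} if its first non-zero entry is positive.

We use three standard facts; see \cite{Bar08}.
\begin{itemize}
\item[(F1)] The map $[S]\mapsto\Phi_S$ extends linearly to the span of the indicator functions of rational polyhedra.
\item[(F2)] (Brion) If $S$ is a rational polyhedron without lines and $K_v$ is its cone of feasible directions at the vertex $v$, then $\Phi_S=\sum_v\Phi_{v+K_v}$.
\item[(F3)] There is a linear map $[K]\mapsto I(K;\xi)$ from the span of the indicator functions of real polyhedral cones to rational functions of $\xi$, with the following properties. It vanishes on lower-dimensional cones and on cones containing a line. If $K$ is pointed and $\xi$ is interior to the dual cone $K^*$, then $I(K;\xi)=\int_Ke^{-\xi\cdot y}dy$. In particular, $I(\CCC(W);\xi)=|\det W|/\prod_j(\xi\cdot w_j)$.
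\end{itemize}

\subsection{Relaxation to a Simple Polyhedron}

Write the constraints of $P$, including $x\geq0$, as $a_j\cdot x\geq b_j$ for $j=1,\dots,m+d$. Suppose the entries of $A$ have absolute value at most $2^s$, where $s\geq1$. By Hadamard's inequality, all minors of the matrix with rows $a_j$ are at most $\Delta=\lceil(\sqrt d\,2^s)^d\rceil$ in absolute value. Put
\[
\epsilon=\frac1{2(d+1)(m+d)^d\Delta},\qquad \delta_j=\sum_{i=0}^dj^i\epsilon^{i+1},\qquad P'=\{x\mid a_j\cdot x\geq b_j-\delta_j\text{ for all }j\}.
\]

\begin{lemma}\label{lem:relax}
We have $P'\cap\ZZ^d=P\cap\ZZ^d$. Exactly $d$ constraints are tight at each vertex of $P'$, and there are at most $2\binom{m+k+1}{k}$ vertices.
\end{lemma}

\begin{proof}
The first claim holds because $0<\delta_j<1$. Suppose $d+1$ constraints are tight at one point. Their normals satisfy a non-trivial integer relation $\sum\mu_ja_j=0$ with $|\mu_j|\leq\Delta$. Hence
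\[
\sum_j\mu_jb_j-\sum_{i=0}^d\epsilon^{i+1}\sum_j\mu_jj^i=0.
\]
By the Vandermonde determinant, the left side is a non-zero integer polynomial evaluated at $\epsilon$. Its non-constant coefficients are at most $1/(2\epsilon)$ in absolute value. So its lowest non-zero term exceeds the sum of the others in absolute value, a contradiction.

Finally, adding the constraint $\sum x_i\leq R$ with $R$ large keeps all vertices and gives a polytope with at most $m+d+1$ facets. The Upper Bound Theorem \cite{McM} now gives the last claim.
\end{proof}

By (F2), it remains to decompose cones $\{x\mid Bx\geq0\}$ with $B\in\ZZ^{d\times d}$ invertible. In the coordinates $y=Bx$, the cone is the orthant and the lattice is $B\ZZ^d$.

\subsection{Signed Decompositions from Labelled Triangulations}

For $L>0$ let $\Sigma_L=\{t\in\RR^d_{\geq0}\mid\sum t_i=L\}$. Consider a triangulation of $\Sigma_L$ in which every vertex $t$ carries a label $\omega(t)\in\RR^d$. For a maximal simplex $\sigma$ with vertices $t^1,\dots,t^d$, put
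\[
\omega(\sigma)=(\omega(t^1),\dots,\omega(t^d)),\qquad \varepsilon_\sigma=\sgn\det(t^1,\dots,t^d)\cdot\sgn\det\omega(\sigma)\in\{-1,0,1\}.
\]
The next lemma is a form of Sperner's lemma. The labels need not lie in the orthant.

\begin{lemma}\label{lem:degree}
Suppose all labels are forward, and $\omega(t)_i=0$ whenever $t_i=0$. Then, outside a finite union of hyperplanes,
\[
[\RR^d_{\geq0}]=\sum_\sigma\varepsilon_\sigma[\CCC(\omega(\sigma))].
\]
\end{lemma}

\begin{proof}
For small $\eta>0$, the form $y_1+\eta y_2+\dots+\eta^{d-1}y_d$ is positive on all labels. Multiply the labels by a positive diagonal matrix, and then each label by a positive scalar. This changes neither the hypotheses nor the claim, and it lets us assume that all labels lie in the hyperplane $\mathcal H=\{\sum y_i=L\}$. Both sides vanish at non-zero points with $\sum y_i\leq0$, so it suffices to compare them on $\mathcal H$.

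Extend $\omega$ affinely on each simplex to a map $\Sigma_L\to\mathcal H$. The homotopy $(1-\lambda)t+\lambda\omega(t)$ keeps the facet $\{t_i=0\}$ inside the hyperplane $\{y_i=0\}$. Hence, at any $y\in\mathcal H$ without zero coordinates, $\omega$ has the same Brouwer degree as the identity, namely $[\Sigma_L](y)$. Suppose also that $y$ lies in no proper subspace spanned by labels. Then this degree is the sum of the Jacobian signs $\varepsilon_\sigma$ over the simplices whose image contains $y$.
\end{proof}

The exceptional hyperplanes are removed by opening facets, as in \cite{KV}.

\begin{lemma}\label{lem:open}
Suppose $[\RR^d_{\geq0}]=\sum_i\varepsilon_i[\CCC(W_i)]$ outside finitely many hyperplanes, with all $W_i$ invertible. Declare the facet of $\CCC(W_i)$ opposite to its $j$-th generator open if and only if the $j$-th row of $W_i^{-1}$ is not forward. Then the identity holds everywhere.
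\end{lemma}

\begin{proof}
For any $y$, the point $y+(\lambda,\lambda^2,\dots,\lambda^d)$ avoids the hyperplanes for all small $\lambda>0$. It lies in the orthant if and only if $y$ does. It lies in $\CCC(W_i)$ if and only if $y$ lies in the half-open cone just described.
\end{proof}

\subsection{Shortest Vectors as Labels}

Let $L$ be a positive integer. In the coordinates $r_i=t_1+\dots+t_i$, the simplex $\Sigma_L$ is given by $0\leq r_1\leq\dots\leq r_{d-1}\leq L$. The hyperplanes $r_i\in\ZZ$ and $r_i-r_j\in\ZZ$ cut it into $L^{d-1}$ simplices. This is the \emph{Freudenthal triangulation}, and its vertices are the integer points of $\Sigma_L$. Two vertices of one simplex differ by plus or minus a $0/1$-vector in the coordinates $r$. So they differ by at most $1$ in each coordinate $t_i$. To each vertex $t$ we attach the norm
\[
\|y\|_t=\Bigl(\sum_i4^{-t_i}y_i^2\Bigr)^{1/2}.
\]

\begin{algorithm}[t]
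\KwIn{An invertible $B\in\ZZ^{d\times d}$ and a positive integer $D$ with $D\ZZ^d\subset B\ZZ^d$.}
\KwOut{A signed sum of symbolic cones equal to $[\{x\mid Bx\geq0\}]$.}
$L=\lfloor(d-1)\log D\rfloor+1$\;
\For{$t\in\Sigma_L\cap\ZZ^d$}{$\omega(t)=$ a forward vector of $B\ZZ^d\setminus\{0\}$ that minimizes $\|\cdot\|_t$\;}
\For{each simplex $\sigma$ of the Freudenthal triangulation with $\varepsilon_\sigma\neq0$}{output $\varepsilon_\sigma$ and the cone generated by $B^{-1}\omega(\sigma)$, opening the facets that Lemma~\ref{lem:open} prescribes for $\omega(\sigma)$\;}
\caption{Decompose\label{alg}}
\end{algorithm}

\begin{theorem}\label{thm:decomp}
Algorithm~\ref{alg} is correct. It outputs at most $(1+(d-1)\log D)^{d-1}$ cones, each of index at most $(4d)^{d/2}$.
\end{theorem}

\begin{proof}
Suppose $t_i=0$. Then $t_j\geq L/(d-1)>\log D$ for some $j$, so the lattice vector $De_j$ satisfies $\|De_j\|_t<1$. Every integer vector $y$ with $y_i\neq0$ has $\|y\|_t\geq1$. Hence $\omega(t)_i=0$, and correctness follows from Lemmas~\ref{lem:degree} and~\ref{lem:open}. The number of cones is at most $L^{d-1}$.

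With respect to any of the norms $\|\cdot\|_t$, the lattice has covolume $2^{-L}|\det B|$. Minkowski's theorem therefore gives $\|\omega(t)\|_t\leq\sqrt d\,(2^{-L}|\det B|)^{1/d}$. If $t$ and $t'$ are vertices of one simplex $\sigma$, then $\|\cdot\|_t\leq2\|\cdot\|_{t'}$. Hadamard's inequality for $\|\cdot\|_t$ now yields
\[
2^{-L}|\det\omega(\sigma)|\leq(2\sqrt d)^d\,2^{-L}|\det B|.
\]
That is, $|\det B^{-1}\omega(\sigma)|\leq(4d)^{d/2}$.
\end{proof}

We may always take $D=|\det B|$. If the cone is given by an integer generator matrix $V$ instead, we may take $D=|\det V|$ and $B=DV^{-1}$.

For example, let $a\geq3$ and consider the lattice $\{y\in\ZZ^2\mid y_1+y_2\equiv0\bmod a\}$ with $D=a$. The ends of $\Sigma_L$ receive the labels $(a,0)$ and $(0,a)$, and all other vertices receive $(1,-1)$. Only two simplices survive, and they write the orthant as a difference of two unimodular cones.

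\subsection{Conversion to Rational Functions}

We translate the cones of Theorem~\ref{thm:decomp} to the corresponding vertex of $P'$ and apply (F1) and \eqref{eq:par}. Each cone contributes at most $(4d)^{d/2}$ terms. This completes the algorithm. If unimodular cones are wanted, a few steps of Barvinok's recursion suffice.

\begin{corollary}\label{cor:unimod}
A $d$-dimensional simplicial cone of index $D$ is a signed sum of at most
\[
d^{\,d(1+\ln\log(4d))}\,(1+(d-1)\log D)^{d-1}
\]
half-open unimodular cones.
\end{corollary}

\begin{proof}
Let $\CCC(W)$ have index $\iota>1$. By Minkowski's theorem, $W^{-1}\ZZ^d$ contains a non-zero vector $\alpha$ with $\|\alpha\|_\infty\leq\iota^{-1/d}<1$. Subtracting a nearest integer vector and changing the sign if necessary, we may also assume that $\|\alpha\|_\infty\leq\frac12$ and that $\alpha$ is forward. Apply Lemma~\ref{lem:degree}, in the coordinates given by $W$, to the subdivision of $\Sigma_1$ at its barycenter, with labels $e_1,\dots,e_d$ and $\alpha$. This gives at most $d$ cones, of indices $|\alpha_j|\iota\leq\min(\iota^{1-1/d},\iota/2)$.

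Start from the cones of Theorem~\ref{thm:decomp}. After $\lceil d\ln\log(4d)\rceil$ rounds we have $\log\iota\leq d/2$, and after $k$ further rounds $\iota=1$. Apply Lemma~\ref{lem:open} once at the end.
\end{proof}

\section{Computational Complexity}\label{sec:complexity}

\subsection{Complexity of Decomposition}

Neighbouring labels are shortest vectors for comparable norms, so they are cheap to update. Arithmetic operations include comparison and division with remainder.

\begin{lemma}[Complexity of Decompose, Algorithm~\ref{alg}]\label{lem:ops}
Let $d$ be fixed, and let $D$ and the entries of $B$ have $O(s)$ bits. Then Algorithm~\ref{alg} can be run with $O(s^{d-1})$ arithmetic operations on integers of $O(s)$ bits.
\end{lemma}

\begin{proof}
For every vertex $t$ we compute a basis $b_1,\dots,b_d$ of $B\ZZ^d$ that is LLL-reduced for $\|\cdot\|_t$. For the first vertex this takes $O(s)$ operations on $O(s)$-bit integers \cite{LLL}. The other $O(s^{d-1})$ vertices are reached by moves $t\mapsto t+e_i-e_j$, each starting from the basis already found for $t$.

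Let $\lambda_1,\dots,\lambda_d$ be the successive minima, and consider the potential $\prod_i\vol(b_1,\dots,b_i)$. By Minkowski's second theorem, it is at least a constant times $\prod_i\lambda_1\cdots\lambda_i$ for every basis. A reduced basis has $\|b_i\|_t\leq2^{(d-1)/2}\lambda_i$, and a move changes all lengths by a factor of at most $2$. So after a move the potential is within a constant factor of its lower bound. Every swap of the LLL algorithm decreases it by a constant factor. Hence a move costs $O(1)$ swaps and $O(1)$ operations.

A reduced basis also satisfies $\prod_i\|b_i\|_t\leq2^{d(d-1)/4}\vol(b_1,\dots,b_d)$. By Cramer's rule, the coefficients of a shortest vector in this basis are therefore at most $2^{d(d-1)/4}$ in absolute value. So $\omega(t)$ is found with $O(1)$ further operations. The sign and the open facets of each cone also take $O(1)$ operations.
\end{proof}

\subsection{Summary of Complexity Analysis}

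\begin{theorem}\label{thm:upper}
Let $m,s\geq1$, let $A\in\ZZ^{m\times d}$ have entries of absolute value at most $2^s$, and let $b\in\ZZ^m$. Let $|I|$ be the encoding length of $(A,b)$.
\begin{enumerate}
\item The algorithm of Section~\ref{sec:alg} solves Problem~\ref{prb} with
\[
N\leq2\binom{m+k+1}{k}(4d)^{d/2}\bigl(d^2(s+\log d)\bigr)^{d-1}
\]
terms.
\item It runs in deterministic time $d^{O(d)}\binom{m+k+1}{k}s^{d-1}|I|^{O(1)}$. If $P$ is bounded, $|P\cap\ZZ^d|$ can be computed within the same time bound.
\item If $d$ is fixed and $\|b\|_\infty\leq2^s$, it can be run with $O(m^ks^{d-1})$ arithmetic operations. Outside the enumeration of the vertices, these act on integers of $O(s)$ bits.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) At each vertex of $P'$ we have $D=|\det B|\leq(\sqrt d\,2^s)^d$, so $L\leq d^2(s+\log d)$. Combine Lemma~\ref{lem:relax}, Theorem~\ref{thm:decomp}, (F1), (F2) and \eqref{eq:par}.

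(2) The vertices of a simple polyhedron can be listed in polynomial time per vertex \cite{AF}. Each vertex cone needs at most $dL^{d-1}$ shortest vectors, and each of these is found deterministically in time $2^{O(d)}|I|^{O(1)}$ \cite{MV}. Each term then takes polynomial time.

To count, substitute $z_i=\exp(\tau R^{i-1})$, where $R$ is an integer larger than $2\|w\|_\infty$ for all generators $w$. No denominator vanishes identically, and $|P\cap\ZZ^d|$ is the sum of the constant terms in $\tau$ of the $N$ fractions. Each constant term is a rational number computable in polynomial time \cite{BP}. We compute each to within $1/(4N)$, add, and round.

(3) There are only $2^{O(s)}$ possible rows of $(A,b)$. So repeated rows can be removed with $O(ms)$ comparisons, after which $\log m=O(s)$. The data of $P'$ then have $O(s)$ bits. Its vertices are found with $O(m\log m+m^k)$ operations by the algorithms of Megiddo \cite{Meg} and Chazelle \cite{Cha}. Now apply Lemma~\ref{lem:ops} at each vertex. For a cone of bounded index $\iota$, the numerator in \eqref{eq:par} is obtained with $O(1)$ operations by reducing the points of $\{0,\dots,\iota-1\}^d$ modulo the generators into $\Pi$.
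\end{proof}

\section{Lower Bounds}\label{sec:lower}

By an expression for a system we mean an expression for the generating function of its non-negative integer solutions.

\begin{theorem}\label{thm:lower}
For every $d\geq2$ there are $c,C>0$ with the following property. For all $m\geq1$ and $s\geq C\log(m+1)$, there are $A\in\ZZ^{m\times d}$ and $b\in\ZZ^m$, with entries of absolute value at most $2^s$, such that:
\begin{enumerate}
\item Every expression for $Ax\geq b$ with all $|c_i|\leq1$ has at least $c\,m^ks^{d-1}$ terms.
\item For all sufficiently large integers $T$, every expression for $Ax\geq Tb$, with arbitrary coefficients, has at least $c\,m^ks^{d-1}$ terms.
\item If $d$ is odd or $m=1$, every expression for $Ax\geq0$, with arbitrary coefficients, has at least $c\,m^ks^{d-1}$ terms.
\item Fix $\kappa\geq d$, and let $c,C$ depend on $\kappa$ too. Every expression for $Ax\geq b$ with all $|c_i|\leq1$ and up to $\kappa$ factors per term has at least $c\,m^k(s/\log(ms))^{d-1}$ terms.
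\end{enumerate}
\end{theorem}

The plan is as follows. We construct about $m^ks^{d-1}$ norms, which we call tests. We choose the lattice so that no lattice vector is short for many tests. Then we show that every expression has a short generator for each test, in an averaged sense.

In this section, $c>0$ and the constants in $O(\cdot)$ depend only on $d$, and on $\kappa$ where it occurs. The value of $c$ may change from line to line.

\subsection{The Hard Systems}

Put $n=m+d-1$. For $y\in\RR^d$, let $g_y$ and $f_y$ be the polynomials of degree at most $d$ that take the value $y_i$ at $i=1,\dots,d$ and satisfy $g_y(0)=1$, $f_y(0)=0$. For $j=1,\dots,n$ write
\[
f_y(j)=\ell_j(y),\qquad g_y(j)=\ell_j(y)-\beta_j.
\]
By Lagrange interpolation, $\beta_j$ and the coefficients of the linear form $\ell_j$ are integers of absolute value at most $n^d$. For $j\leq d$ we have $\ell_j(y)=y_j$ and $\beta_j=0$. Let
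\[
Q=\{y\mid\ell_j(y)\geq\beta_j\text{ for }j=1,\dots,n\}\subset\RR^d_{\geq0}.
\]
A non-zero polynomial of degree at most $d$ has at most $d$ roots. Hence any $d$ of the $\ell_j$ are linearly independent, and $Q$ is simple. Fix $H=(m+1)^{O(1)}$ that is at least $n^d$ and bounds the absolute values of all minors of the matrix with rows $(\ell_j,\beta_j)$. Then $Q$ has at most $H$ vertices.

Let $\mathcal J$ be the set of tuples $J=(j_1<\dots<j_d)$ formed by $k$ disjoint pairs of consecutive integers in $\{1,\dots,m+2k-1\}$, followed by $j_d=n$ if $d$ is odd. Then
\[
|\mathcal J|=\binom{m+k-1}{k}\geq \frac{m^k}{k!},
\]
and each $J\in\mathcal J$ is determined by its first $d-1$ entries. The polynomial $\prod_{j\in J}(1-X/j)$ is non-negative at $1,\dots,n$. So $Q$ has a vertex $v_J$ at which exactly the constraints in $J$ are tight. Put $\Delta_J=|\det(\ell_{j_1},\dots,\ell_{j_d})|$, so that $1\leq\Delta_J\leq H$.

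Let $h\geq C_0\log(m+1)$ be an integer, and put $E=Hh$. By taking the constant $C_0$ large, we may assume that
\begin{equation}\label{eq:conv}
\text{$h$ and $E$ exceed any given constant, and any given power of $E$ is at most $2^h$.}
\end{equation}
We use this finitely often, for constants and exponents that do not depend on $C_0$. Choose a prime $q$ with $0\leq\log q-3dh(1+2+\dots+d)\leq1$. For $r\in\{0,\dots,q-1\}^{d-1}$, define
\[
Mx=\Bigl(x_1,\dots,x_{d-1},\ qx_d-\sum_{i<d}r_ix_i\Bigr),\qquad
\Lambda=M\ZZ^d=\Bigl\{y\in\ZZ^d\ \Big|\ y_d+\sum_{i<d}r_iy_i\equiv0\bmod q\Bigr\}.
\]
Our system $Ax\geq b$ consists of the $m$ inequalities
\begin{equation}\label{eq:system}
\ell_j(Mx)\geq q^5\beta_j,\qquad j=d,\dots,n.
\end{equation}
Its entries are at most $q^5H\leq2^{C_1h}$ in absolute value, with $C_1=O(1)$. We take $h=\lfloor s/C_1\rfloor$, which is admissible when $C$ is large.

Since $Mx\geq0$ implies $x\geq0$, the map $M$ sends the non-negative integer solutions of \eqref{eq:system} bijectively onto $\Lambda\cap q^5Q$. From now on we work in the coordinates $y=Mx$. Thus all exponents lie in $\Lambda$, and a basis $W$ of $\RR^d$ contained in $\Lambda$ has index $\ind W=|\det W|/q$.

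\subsection{Tests and the Choice of the Lattice}

Let $G$ be a large integer depending only on $d$. A \emph{test} is a pair $p=(J,t)$ with $J\in\mathcal J$ and $t=(t_2,\dots,t_d)$, where $t_i-3idh$ is a multiple of $G$ in $[0,h]$. There are at least $cm^kh^{d-1}$ and at most $E^d$ tests. Define
\[
\rho_i=2^{t_i}\ \ (i\geq2),\qquad\rho_1=\frac{q\Delta_J}{\rho_2\cdots\rho_d},\qquad
\psi_p(y)=\Bigl(\frac{\ell_{j_i}(y)}{\rho_i}\Bigr)_{i=1}^d,\qquad|y|_p=\|\psi_p(y)\|_\infty.
\]
The lattice $\psi_p(\Lambda)$ has covolume $1$. We have $(3i-1)dh\leq\log\rho_i\leq(3i+1)dh$ for all $i$, including $i=1$. For any two tests, with radii $\rho_i$ and $\rho_i'$, the definitions therefore give
\begin{equation}\label{eq:radii}
\rho_1\geq2^{4h},\qquad\rho_i'\leq2^{-2h}\rho_l\ \text{ for }i<l,\qquad\rho_d\leq2^{-5h}q.
\end{equation}
For $p=(J,t)$ and $p'=(J',t')$, put $\delta(p,p')=\|t-t'\|_\infty$ if $J=J'$, and $\delta(p,p')=h$ otherwise. If $G$ is large, then \eqref{eq:conv} gives, for every $p$,
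\begin{equation}\label{eq:sum}
\sum_{p'\neq p}2^{-\delta(p,p')/(4d)}\leq\sum_{0\neq u\in G\ZZ^{d-1}}2^{-\|u\|_\infty/(4d)}+E^d2^{-h/(4d)}\leq4^{-d-1}.
\end{equation}

\begin{lemma}\label{lem:lattice}
There are a choice of $r$ and a set $\PPP$ containing at least half of the tests such that, for all $w\in\Lambda\setminus\{0\}$ and all distinct $p,p'\in\PPP$,
\[
|w|_p>\tfrac1{16}\qquad\text{and}\qquad\max(|w|_p,|w|_{p'})>2^{\delta(p,p')/(2d)}.
\]
\end{lemma}

\begin{proof}
Choose $r$ uniformly at random. A fixed $y\in\ZZ^d\setminus q\ZZ^d$ lies in $\Lambda$ with probability at most $1/q$. If $|y|_p\leq2^h$, then $\|y\|_\infty\leq2^hdH\rho_d<q$. So no non-zero point of $q\ZZ^d$ occurs in the sets considered below.

Consider a parallelepiped $\{y\mid|\ell_j(y)|\leq R_j\text{ for }j\in F\}$, where $|F|=d$ and all $R_j\geq dH$. Call $\prod_{j\in F}R_j/|\det(\ell_j)_{j\in F}|$ its \emph{size}. The unit cubes centered at its integer points lie in its double. So it contains at most $4^d$ times its size many integer points.

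The set $\{|y|_p\leq\frac1{16}\}$ has size $16^{-d}q$. It therefore contains a non-zero point of $\Lambda$ with probability at most $4^{-d}$.

Now let $p'\neq p$ and $\delta=\delta(p,p')$. We claim that $\{|y|_p\leq1,\ |y|_{p'}\leq1\}$ lies in such a parallelepiped of size at most $2^{-\delta}q$.

If $J=J'$, use the radii $\min(\rho_i,\rho_i')$. We have $\prod\rho_i=\prod\rho_i'=q\Delta_J$, and some ratio $\rho_i/\rho'_i$ equals $2^{\pm\delta}$. This proves the claim in this case.

If $J\neq J'$, let $i$ be the first position with $j_i\neq j_i'$. Then $i<d$. If $j_i'\in J$, define $l>i$ by $j_l=j_i'$; otherwise put $l=d$. In the description of $\{|y|_p\leq1\}$, replace the $l$-th constraint by $|\ell_{j'_i}(y)|\leq\rho_i'$. The $d$ forms are still distinct, so their determinant is a non-zero integer. By \eqref{eq:radii}, the size is at most $q\Delta_J2^{-2h}\leq2^{-h}q$, as claimed.

Dilating by $2^{\delta/(2d)}$, we find that the second inequality of the lemma fails for some $w$ with probability at most $4^d2^{-\delta/2}$. By \eqref{eq:sum}, a given test $p$ is involved in some failure with probability at most $4^{-d}+\frac14<\frac12$. So for some $r$, at least half of the tests are involved in none.
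\end{proof}

Fix such $r$ and $\PPP$. For a finite list $\WWW$ of non-zero vectors of $\Lambda$, possibly with repetitions, put
\[
\wt_p(\WWW)=\sum_{w\in\WWW}\min\bigl(1,|w|_p^{-1/2}\bigr).
\]

\begin{lemma}\label{lem:weight}
If $\wt_p(\WWW)\geq c$ for all $p\in\PPP$, then $|\WWW|\geq c'm^ks^{d-1}$ for a constant $c'>0$.
\end{lemma}

\begin{proof}
Given $w$, let $p_0\in\PPP$ minimize $|w|_p$. By Lemma~\ref{lem:lattice}, $|w|_p>2^{\delta(p,p_0)/(2d)}$ for all other $p\in\PPP$. So \eqref{eq:sum} gives $\sum_{p\in\PPP}\min(1,|w|_p^{-1/2})\leq2$. Summing over $w$ yields $2|\WWW|\geq c|\PPP|$.
\end{proof}

We probe a test $p$ with uniformly random points of the two boxes
\[
X_p=\psi_p^{-1}\bigl([\tfrac12,1]^d\bigr),\qquad\Theta_p=\psi_p^{\top}\bigl([\tfrac12,1]^d\bigr).
\]
Let $\theta\in\Theta_p$ be uniform and $y\neq0$. Then $\theta\cdot y$ is the inner product of $\psi_p(y)$ with a uniform point of $[\frac12,1]^d$. Conditioning on all coordinates of that point but one gives the first bound below, and integrating it gives the second:
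\begin{equation}\label{eq:anti}
\Pr\bigl(|\theta\cdot y|\leq\eta\bigr)\leq\frac{4\eta}{|y|_p},\qquad\mathbb E\,|\theta\cdot y|^{-1/2}\leq4|y|_p^{-1/2}.
\end{equation}
Almost surely, $\theta\cdot w\neq0$ for all $w\in\Lambda\setminus\{0\}$, and we always assume this.

\subsection{Bounded Coefficients}

Here we evaluate on the unit torus, where every numerator has modulus $1$. Write $\ee(x)=e^{2\pi\mathrm ix}$, and let $\langle x\rangle$ be the distance from $x$ to $\ZZ$. Let $\Phi(\theta)$ be the value of the generating function of $\Lambda\cap q^5Q$ under the substitution $z^w=\ee(\theta\cdot w)$. Put $Z=E^{d+2}$.

Given $\theta$ and $\tau>0$, call $\lambda\in[\tau,2\tau]$ \emph{safe} for a list $\WWW$ if
\[
\langle\lambda\,\theta\cdot w\rangle\geq\min\bigl(\tau|\theta\cdot w|,\,Z^{-2}\bigr)\qquad\text{for all }w\in\WWW.
\]
If $\tau|\theta\cdot w|\leq\frac14$, this inequality holds for every $\lambda$. Otherwise $\lambda\,\theta\cdot w$ runs through an interval of length more than $\frac14$, and the inequality fails for a proportion of at most $18Z^{-2}$ of the $\lambda$. Hence
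\begin{equation}\label{eq:safe}
\text{if $|\WWW|\leq E^{d+1}$, the proportion of unsafe $\lambda$ is less than $1/(8H)$.}
\end{equation}

\begin{lemma}\label{lem:large}
Let $p\in\PPP$ and $q^{-2}\leq\tau\leq Z^{-d-3}$. With probability at least $\frac12$ over $\theta\in\Theta_p$, we have $|\Phi(\lambda\theta)|\geq c\tau^{-d}$ for a proportion of at least $1/(8H)$ of all $\lambda\in[\tau,2\tau]$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:decomp}, with respect to $\Lambda$ and with $D\leq qH$, to the feasible cone $K_v$ at every vertex $v$ of $Q$. This gives at most $H\cdot O(h)^{d-1}\leq E^d$ cones of index $O(1)$. Let $\WWW_0$ be the list of their generators, so that $|\WWW_0|\leq E^{d+1}$.

The vertices of $Q$ have denominators at most $H$. So distinct vertices satisfy $|v-v'|_p\geq1/(H^2\rho_d)\geq1/q$. By \eqref{eq:anti} and Lemma~\ref{lem:lattice}, with probability at least $1-64/E-4H^2/q\geq\frac12$ we have
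\[
|\theta\cdot w|\geq1/Z\ \text{ for all }w\in\WWW_0,\qquad|\theta\cdot(v-v')|\geq q^{-2}\ \text{ for all vertices }v\neq v'.
\]
Fix such a $\theta$, and let $\lambda$ be safe for $\WWW_0$. Consider one of the cones, with generator matrix $W$ and apex $q^5v$. Put $x_j=\lambda\,\theta\cdot w_j$, so that $|x_j|\geq\langle x_j\rangle\geq\tau/Z$. We claim that its generating function \eqref{eq:par} takes the value
\[
\ee(\lambda q^5\theta\cdot v)\,\frac{\ind W}{\prod_j(-2\pi\mathrm ix_j)}+O\bigl(Z^2(Z/\tau)^{d-1}\bigr).
\]
Suppose first that $\tau|\theta\cdot w_j|\leq\frac14$ for all $j$. Then the main term is correct up to a factor $1+O(\max_j|x_j|)$, so the error is $O((Z/\tau)^{d-1})$. Otherwise $\langle x_j\rangle\geq Z^{-2}$ for some $j$. Then both the generating function and the main term are $O(Z^2(Z/\tau)^{d-1})$. This proves the claim.

We sum over all cones, using (F1)--(F3), and obtain
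\begin{equation}\label{eq:approx}
\Phi(\lambda\theta)=\frac{F(\lambda)}{(-2\pi\mathrm i\lambda)^d}+O\bigl(Z^{d+2}\tau^{1-d}\bigr),\qquad
F(\lambda)=\sum_v\ee(\lambda q^5\theta\cdot v)\,\frac{I(K_v;\theta)}{q}.
\end{equation}
The error is $O(\tau^{-d}/Z)$.

Let $R$ be the largest of the numbers $|I(K_v;\theta)|/q$, attained at $v^*$. The map $\psi_p$ has determinant $\pm1/q$ and sends $K_{v_J}$ to the orthant. So $I(K_{v_J};\theta)/q$ is the reciprocal of a product of $d$ numbers in $[\frac12,1]$, and $R\geq1$. For $v\neq v^*$ we have $\tau q^5|\theta\cdot(v-v^*)|\geq q$. Thus the mean of $\ee(\lambda q^5\theta\cdot(v-v^*))$ over $\lambda\in[\tau,2\tau]$ has modulus at most $1/q$. Consequently
\[
\operatorname{mean}|F|\geq\bigl|\operatorname{mean}F(\lambda)\,\ee(-\lambda q^5\theta\cdot v^*)\bigr|\geq R(1-H/q)\geq\tfrac34R.
\]
Since $|F|\leq HR$ everywhere, $|F|\geq R/2\geq\frac12$ for a proportion of at least $1/(4H)$ of the $\lambda$. Discard the unsafe ones by \eqref{eq:safe}, and apply \eqref{eq:approx}.
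\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}, parts (1) and (4)]
Consider an expression with $N$ terms, $|c_i|\leq1$ and $\kappa_i\leq\kappa$. We may assume $N\leq E^d$, since otherwise $N>|\PPP|$ and we are done. The list $\WWW$ of its generators then has at most $E^{d+1}$ members.

Let $p\in\PPP$, let $\tau$ be as in Lemma~\ref{lem:large}, and let $\theta$ satisfy the conclusion of that lemma. By \eqref{eq:safe}, some $\lambda$ with $|\Phi(\lambda\theta)|\geq c\tau^{-d}$ is safe for $\WWW$. Since $|1-\ee(x)|\geq\langle x\rangle$, the triangle inequality gives
\begin{equation}\label{eq:key}
c\tau^{-d}\leq\sum_{i=1}^N\prod_{j=1}^{\kappa_i}\max\Bigl(\frac1{\tau|\theta\cdot w_{i,j}|},\,Z^2\Bigr).
\end{equation}

(1) Here $\kappa=d$, and we take $\tau=q^{-2}$. The right side of \eqref{eq:key} is at most $NZ^{2d}+\tau^{-d}\sum_{w\in\WWW}|\theta\cdot w|^{-d}$. As $NZ^{2d}\leq2^h$ is negligible compared with $\tau^{-d}$, we get $\sum_w|\theta\cdot w|^{-d}\geq c$. Either some $|\theta\cdot w|$ is less than $1$, or $|\theta\cdot w|^{-1/2}\geq|\theta\cdot w|^{-d}$ for all $w$. In both cases,
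\[
\sum_{w\in\WWW}\min\bigl(1,|\theta\cdot w|^{-1/2}\bigr)\geq c.
\]
This holds with probability at least $\frac12$. Taking expectations and using \eqref{eq:anti} gives $\wt_p(\WWW)\geq c$. Since $|\WWW|\leq dN$, Lemma~\ref{lem:weight} finishes the proof.

(4) Take $\tau=Z^{-2\kappa-d-3}$. Suppose $|w|_p\geq Z/\tau$ for all $w\in\WWW$. By \eqref{eq:anti}, with probability at least $1-4/E>\frac12$ all generators satisfy $\tau|\theta\cdot w|\geq1$. Then \eqref{eq:key} gives $c\tau^{-d}\leq Z^{2\kappa+1}$, which is false.

So for every $p\in\PPP$ some generator has $|w|_p<Z/\tau=E^{O(1)}$. If the same $w$ serves $p$ and $p'$, then $\delta(p,p')\leq2d\log(Z/\tau)<h$ by Lemma~\ref{lem:lattice} and \eqref{eq:conv}. The two tests then have the same $J$, and $\|t-t'\|_\infty=O(\log E)$. Hence each $w$ serves $O((\log E)^{d-1})$ tests. Since $\log E=O(\log(ms))$, the claim follows.
\end{proof}

\subsection{Arbitrary Coefficients}

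Large coefficients defeat the triangle inequality, so we now argue with supports. Let $W$ be a basis of $\RR^d$ contained in $\Lambda$, with dual basis $w_1^*,\dots,w_d^*$. We say that $W$ \emph{covers} $(x,\xi)$ if
\[
(\xi\cdot w_j)(w_j^*\cdot x)>0\qquad\text{for all }j.
\]
Let $W^\xi$ arise from $W$ by reversing the columns with $\xi\cdot w_j<0$. For generic $\xi$, the basis $W$ covers $(x,\xi)$ if and only if $x$ is interior to $\CCC(W^\xi)$.

\begin{lemma}\label{lem:cover}
Let $S$ be a $d$-dimensional rational polyhedron without lines. Suppose that, for infinitely many positive integers $T$, the generating function of $\Lambda\cap TS$ has an expression with at most $N$ terms. Then there is a list of at most $N$ bases $W_i\subset\Lambda$ with the following property. If $K$ is the feasible cone of $S$ at a vertex, then for almost all $(x,\xi)\in K\times K^*$,
\begin{equation}\label{eq:cover}
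\sum_{i\,:\,W_i\text{ covers }(x,\xi)}\frac1{\ind W_i}\geq1.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Expansion.} Choose $\xi_0$ interior to the dual of the recession cone of $S$, with $\xi_0\cdot w\neq0$ for all $w\in\Lambda\setminus\{0\}$. Using $1/(1-z^w)=-z^{-w}/(1-z^{-w})$, we arrange that $\xi_0$ is positive on all generators. All series then converge on a common open set. Comparing coefficients writes $[\Lambda\cap TS]$ as a linear combination of the coefficient functions of the terms.

If a term does not have $d$ independent generators, its coefficient function is supported on a hyperplane. Otherwise it is the indicator function of the intersection of the coset $\Gamma_i=u_i+W_i\ZZ^d$ with the cone $u_i+\CCC(W_i)$.

\emph{Passage to the limit.} A sublattice of bounded index has only finitely many possibilities, and so do its cosets. We pass to a subsequence of the $T$ along which the number of terms is constant and each term is of one of two kinds.
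\begin{itemize}
\item \emph{Sparse:} it is supported on a hyperplane for all $T$, or $\ind W_i\to\infty$.
\item \emph{Dense:} its coset $\Gamma_i$ does not depend on $T$.
\end{itemize}
The support of a sparse term meets a cube of side $O(T)$ in $o(T^d)$ points. This is clear for hyperplanes. For cosets, take a triangular basis with diagonal entries $a_j>0$. The number of points is at most $\prod_j(1+O(T)/a_j)$, and $\max_j a_j\to\infty$.

For a dense term, describe $T^{-1}u_i+\CCC(W_i)$ by $d$ inequalities $\nu_j\cdot y\geq\alpha_j$ with unit normals, where $\nu_j\cdot w_{i,l}=0$ for $l\neq j$. Along a further subsequence, each $\nu_j$ converges and each $\alpha_j$ converges in $[-\infty,\infty]$. Let $S_i$ be the possibly empty polyhedron defined by the limiting inequalities.

Call $i$ \emph{regular} if the limiting normals are linearly independent. In this case the matrix with rows $\nu_j$ has bounded inverse, and its product with $W_i$ is diagonal. So the diagonal entries $\nu_j\cdot w_{i,j}$ are comparable to $\|w_{i,j}\|\geq1$. Their product is at most $|\det W_i|$, which is constant. Hence $W_i$ is bounded, and we may assume that it is constant. Our list consists of the $W_i$ with $i$ regular.

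Let $\Lambda'$ be the intersection of $\Lambda$ with the lattices $W_i\ZZ^d$ of all dense terms. It has finite index in $\Lambda$. Fix $a\in\Lambda$, and fix a point $y$ that lies neither on a limiting hyperplane nor on a facet hyperplane of $S$. Take a small cube $U$ around $y$. For large $T$, each cone of a dense term contains or misses $TU$ according to whether $y\in S_i$. Moreover, some point of $(a+\Lambda')\cap TU$ avoids the supports of all sparse terms. Evaluating at this point gives
\begin{equation}\label{eq:limit}
[S](y)=\sum_{i\text{ dense}}c_i\,[\Gamma_i](a)\,[S_i](y),
\end{equation}
where the $c_i$ are the coefficients belonging to $T$. As $y$ and $a$ vary, only finitely many different linear conditions on the $c_i$ arise. So a single large $T$ provides coefficients for which \eqref{eq:limit} holds for all such $y$ and $a$.

\emph{Localization.} Let $v$ be a vertex of $S$ with feasible cone $K$. Evaluate \eqref{eq:limit} at $v+\epsilon y$ and let $\epsilon\to0^+$. This replaces $S$ by $K$, and each $S_i$ by its feasible cone at $v$, which is empty if $v\notin S_i$. The new identity holds outside finitely many hyperplanes through the origin. A non-empty feasible cone of $S_i$ contains a line unless it is defined by $d$ independent inequalities. In that case $i$ is regular and the cone is $\CCC(W_i)$. Let $\mathcal I$ be the set of these $i$. By (F3),
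\[
I(K;\cdot)=\sum_{i\in\mathcal I}c_i\,[\Gamma_i](a)\,I(\CCC(W_i);\cdot).
\]
Now let $\xi$ be a generic interior point of $K^*$. Replacing $W_i$ by $W_i^\xi$ changes $I(\CCC(W_i);\cdot)$ at most by a sign. After this replacement, all the functions are convergent integrals in a neighbourhood of $\xi$. By uniqueness of the Laplace transform,
\[
[K]=\sum_{i\in\mathcal I}\pm c_i\,[\Gamma_i](a)\,[\CCC(W_i^\xi)]\qquad\text{almost everywhere}.
\]
So for almost every $x\in K$, every $a\in\Lambda$ lies in a coset $\Gamma_i$ for which $W_i$ covers $(x,\xi)$. Since $\Gamma_i$ has density $1/\ind W_i$ in $\Lambda$, inequality \eqref{eq:cover} follows.
\end{proof}

\begin{lemma}\label{lem:prob}
Let $p$ be a test, and suppose that \eqref{eq:cover} holds for almost all $(x,\xi)\in X_p\times\Theta_p$. Then the list $\WWW$ of all columns of the $W_i$ satisfies $\wt_p(\WWW)\geq c$.
\end{lemma}

\begin{proof}
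We use the coordinates $\psi_p$. In them, $x$ and $\xi$ are independent uniform points of $[\frac12,1]^d$, and a basis $W$ of index $D$ has determinant $\pm D$. By Hadamard's inequality for $W^{-1}$, there is a $j$ with $\|w_j^*\|_\infty\geq d^{-1/2}D^{-1/d}$. If $W$ covers $(x,\xi)$, all summands in
\[
\sum_l(\xi\cdot w_l)(w_l^*\cdot x)=\xi\cdot x\leq d
\]
are positive, and so $|\xi\cdot w_j|\,|w_j^*\cdot x|\leq d$. Apply Markov's inequality, and then \eqref{eq:anti} to both $\xi$ and $x$. This gives
\[
\Pr(W\text{ covers }(x,\xi))\leq\sqrt d\ \mathbb E|\xi\cdot w_j|^{-1/2}\ \mathbb E|w_j^*\cdot x|^{-1/2}=O\bigl(D^{1/(2d)}|w_j|_p^{-1/2}\bigr).
\]
Hence the expected contribution of $W$ to \eqref{eq:cover} is $O(\min(1,|w_j|_p^{-1/2}))$. Sum over the list.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}, parts (2) and (3)]
(2) Suppose that infinitely many of the systems $Ax\geq Tb$ have an expression with at most $N$ terms. Apply Lemma~\ref{lem:cover} to $S=Q$. For $p=(J,t)\in\PPP$, the feasible cone at $v_J$ is $K=\{y\mid\ell_j(y)\geq0\text{ for }j\in J\}$. So $X_p\subset K$ and $\Theta_p\subset K^*$. Lemmas~\ref{lem:prob} and~\ref{lem:weight} give $N\geq cm^ks^{d-1}$.

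(3) If $m=1$, then $b=0$ and the claim follows from (2). Let $d$ be odd. Apply Lemma~\ref{lem:cover} to the cone $S=K=\{y\mid\ell_j(y)\geq0\text{ for }j=1,\dots,n\}$, which satisfies $TS=S$. Clearly $\Theta_p\subset K^*$. As in (2), it suffices to check that $X_p\subset K$.

Let $y^1,\dots,y^d$ be the basis dual to $\ell_{j_1},\dots,\ell_{j_d}$. The polynomial $f_{y^d}$ is a positive multiple of $X\prod_{i<d}(X-j_i)$. The roots $j_1,\dots,j_{d-1}$ come in consecutive pairs, so $\ell_j(y^d)>0$ for $j\notin J$. Every $\ell_j(y^i)$ is a quotient of two minors. Hence $\ell_j(y^d)\geq1/H$ and $|\ell_j(y^i)|\leq H$. For $x\in X_p$ and $j\notin J$, \eqref{eq:radii} now gives
\[
\ell_j(x)\geq\frac{\rho_d}{2H}-dH\rho_{d-1}>0.
\]
For $j\in J$ we have $\ell_j(x)>0$ by the definition of $X_p$.
\end{proof}

\begin{corollary}\label{cor:cones}
Fix $d\geq2$, and consider identities $[S]=\sum_{i=1}^N\alpha_i[C_i]$ with half-open unimodular cones $C_i$, arbitrary apices and arbitrary $\alpha_i\in\mathbb C$.
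\begin{enumerate}
\item The least possible $N$, maximized over all simplicial cones $S$ of index at most $D$, is $\Theta((\log D)^{d-1})$ as $D\to\infty$.
\item If $S$ is the polyhedron of the system in Theorem~\ref{thm:lower}, then $N\geq c\,m^ks^{d-1}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Dilating the identity by $T$ gives an expression with $N$ terms for $\Phi_{TS}$. So (2) follows from Theorem~\ref{thm:lower}(2). For $m=1$, the polyhedron is the simplicial cone generated by the columns of $qM^{-1}$, of index $q^{d-1}=2^{O(s)}$. Taking $s$ to be a small constant multiple of $\log D$ gives the lower bound in (1). The upper bound is Corollary~\ref{cor:unimod}.
\end{proof}

\section{Comparison with Related Work}\label{sec:related}

\subsection{Comparison with Recursive Decompositions}

For fixed $d$, the bound \eqref{eq:BZ} for Polyhedral Omega has order $m^ds^{\gamma_d}$, while ours has order $m^{\lfloor d/2\rfloor}s^{d-1}$. The gain in $m$ comes from known tools, namely perturbation (compare \cite{EC}), the Upper Bound Theorem and vertex enumeration. The new ingredients are Theorem~\ref{thm:decomp} and the lower bounds. For $d=2$, the order $\log D$ for a single cone is already attained by continued fractions.

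A running time of $|I|^{O(d)}$ is sometimes quoted for Barvinok's algorithm. The analysis of its recursion, however, gives the exponent $\gamma_d$; see \cite{Bar08,DK,DDHSW}. Theorem~\ref{thm:upper} does achieve $|I|^{O(d)}$.

Stopping at cones of small index is due to K\"oppe \cite{Kop}, and half-open decompositions to K\"oppe and Verdoolaege \cite{KV}. Further decomposition methods in the partition analysis tradition appear in \cite{TXZ,XXZ,XZ}. Theorem~\ref{thm:lower} applies to any method whose output has the form \eqref{eq:expr}. Algorithms whose cost is polynomial in the entries or the minors of $A$, such as \cite{DDHSW,GZ}, address a different range of parameters.

\subsection{Comparison with the Geometry of Numbers}

Following short vectors through a family of diagonal norms is the idea behind the continued fractions of Minkowski and Voronoi; see \cite{KU}. Barvinok's recursion has a close relative in the modular symbol algorithm of Ash and Rudolph \cite{AR}. Gunnells \cite{Gun} used Voronoi reduction to decompose modular symbols in $\mathbb Q$-rank one. Algorithm~\ref{alg} is in the same spirit, with a fixed grid in place of the Voronoi cells. The random lattices of Lemma~\ref{lem:lattice} are those of the classical proof of the Minkowski--Hlawka theorem, and $Q$ is modelled on the duals of cyclic polytopes.

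The exponent $d-1$ also governs the number of vertices of the integer hull. The upper bound there is due to Cook, Hartmann, Kannan and McDiarmid \cite{CHKM}, and the lower bound to B\'ar\'any, Howe and Lov\'asz \cite{BHL}. These results do not directly bound the length of an expression from below, because terms may cancel.

\section{Summary and Future Research}\label{sec:summary}

For fixed $d\geq2$ and $s\geq C\log(m+1)$, both the output length and the number of arithmetic operations needed for rfsLDS are $\Theta(m^{\lfloor d/2\rfloor}s^{d-1})$ in the worst case (Theorems~\ref{thm:upper} and~\ref{thm:lower}). Optimal signed unimodular decompositions have $\Theta((\log D)^{d-1})$ cones in the worst case (Corollary~\ref{cor:cones}).

Some questions are left open. For even $d$ and growing $m$, our sharp lower bound for general expressions needs either bounded coefficients or a large right-hand side. We do not know whether both conditions can be dropped at once. If more than $d$ factors are allowed, as in the short rational functions of Barvinok and Woods \cite{BW}, a gap of $(\log ms)^{d-1}$ remains. We have not determined the true order for $s<C\log(m+1)$, nor the best dependence of the constants on $d$. Finally, our lower bounds concern the generating function. They do not exclude a faster way of computing only the number of solutions.

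\end{document}
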